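\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{center}\LARGE\bf
On Taylor columns and Stewartson's drag law for stationary Navier--Stokes equations with the Coriolis force in exterior domains
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip5mm

\begin{center}
\begin{minipage}{125mm}
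\footnotesize
{\sc Abstract.}
We study a rigid body that moves steadily along the axis of an unbounded rotating viscous fluid. For every nonzero rotation speed, and without smallness or symmetry, we prove that every solution with finite Dirichlet integral satisfies the energy equality and is asymptotic to an explicit self-similar column. In particular, the Liouville theorem for such solutions holds in the rotating case. For a body of revolution of radius $a$, we then prove that under fast rotation the flow converges to the Taylor column and the drag obeys the formula $\frac{16}{3}\varrho\,\omega\,\mathcal{U}a^{3}$ predicted by Stewartson in 1952. This holds for all such solutions when the Reynolds number tends to zero, and for all axisymmetric ones at any fixed Reynolds number. The proofs treat the Coriolis force as the principal term at low frequencies, where the system becomes a third order evolution equation in the axial variable.
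\end{minipage}
\end{center}

\section{Introduction}

Let a rigid body $K\subset\R^3$ translate with constant velocity $Ue_3$ through a viscous incompressible fluid which rotates about $e_3=(0,0,1)$. In rotating coordinates attached to the body, a steady flow solves
\begin{equation}\label{NSC}
\begin{cases}
-\Delta u+\Omega\, e_3\times u+((u-Ue_3)\cdot\nabla)u+\nabla p=0, & x\in D:=\R^3\setminus K,\\
\dv u=0, & x\in D,\\
u=Ue_3 \ \text{ on }\partial K,\qquad u(x)\to0\ \text{ as }|x|\to\infty .
\end{cases}
\end{equation}
Here $u$ is the velocity relative to the undisturbed fluid and $p$ is the reduced pressure. The set $K$ is the closure of a bounded open set with smooth boundary, possibly empty, and $D$ is connected. If the fluid has density $\varrho$, kinematic viscosity $\nu$ and angular velocity $\omega$, and the body has speed $\mathcal U$, then $\Omega=2\omega/\nu$ and $U=\mathcal U/\nu$, and forces are measured in units of $\varrho\nu^2$. For a fixed body, $U$ thus plays the role of the Reynolds number and $\Omega$ that of the Taylor number. Our goal is to derive from \eqref{NSC} the column of fluid that accompanies the body, and the drag that it causes.

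Let us first summarize what is known for $\Omega=0$. Leray~\cite{Le} constructed solutions with finite Dirichlet integral, now called D-solutions, for all data. If $U\ne0$, Babenko~\cite{Ba} proved that every D-solution is physically reasonable in the sense of Finn~\cite{Fi}. It then satisfies the energy equality and has the Oseen wake as its far field; see Galdi~\cite{Ga}. For exterior flows without translation, the far field is known for small data~\cite{KS}. Whether a D-solution in $\R^3$ with $U=0$ must vanish is the well-known Liouville problem \cite[Remark~X.9.4]{Ga}. Recent results on it, such as \cite{KTW,LL}, still require additional hypotheses.

We turn to $\Omega\neq0$. Taylor~\cite{Ta} observed in 1922 that a sphere moving slowly along the axis carries a column of fluid with it. Stewartson~\cite{St} solved a linearized inviscid initial value problem for a sphere of radius $a$ and obtained the ultimate drag
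\begin{equation}\label{Stew}
\tfrac{16}{3}\,\varrho\,\omega\,\mathcal U a^3 .
\end{equation}
Moore and Saffman~\cite{MS} found the same value for steady viscous flow by a formal boundary layer analysis of the linearized equations. They selected the solution by a hypothesis of minimal singularity at the edge of the column. The far field of the linearized problem was computed by Childress~\cite{Ch}, and series expansions and integral equations for that problem support \eqref{Stew}; see \cite{We,VU,TS}. Maxworthy~\cite{Ma}, however, measured a drag about one and a half times as large. The role of the container in this discrepancy was examined in \cite{HMW} and, by simulation of the full equations, in \cite{ABM}. To our knowledge, \eqref{Stew} has not been proved for the Navier--Stokes equations.

The rigorous stationary theory closest to our work concerns other geometries. Konieczny and Yoneda~\cite{KY} constructed solutions in $\R^3$ for large forces and fast rotation. Dalibard and Prange~\cite{DP} solved the linear problem above a rough surface, and analyzed the characteristic roots that govern the dependence on $x_3$. Dalibard and G\'erard-Varet~\cite{DG} treated the corresponding nonlinear problem for small data. Recently, Okazaki~\cite{Ok} solved the half-space problem for large scale-critical data and fast rotation. He regards $x_3$ as an evolution variable and splits the horizontal frequency at $|\xi'|\sim|\Omega|^{1/2}$. Above this threshold the Coriolis term is a perturbation. Below it, the Coriolis term is the principal part, and the flow consists of a layer of thickness $|\Omega|^{-1/2}$ and a slow mode $e^{-x_3|\xi'|^3/|\Omega|}$. These nonlinear results all concern small solutions.

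We apply this splitting to D-solutions of \eqref{NSC} of any size, for which the slow mode turns out to be the Taylor column. After a reflection we may assume that $\Omega>0$. Our principal result can be summarized as follows.
\vskip2mm
\noindent{\bf Simplified statement of Theorem~\ref{thm2}.}
Let $K$ be a ball of radius $a$, and fix any Reynolds number. As the Taylor number tends to infinity, the drag of every axisymmetric D-solution is asymptotic to \eqref{Stew}. If the Reynolds number tends to zero as well, at any rate, no symmetry of the solution is needed.
\vskip2mm

The precise statements require some notation. We write $x=(x',x_3)$, $u=(u_h,u_3)$, $\nabla'=(\partial_1,\partial_2)$, $\nabla^\perp=(-\partial_2,\partial_1)$, $\Delta'=\partial_1^2+\partial_2^2$ and $\Lambda=(-\Delta')^{1/2}$. A vector $\xi'\in\R^2$ is identified with $(\xi',0)$. We put
\[
v:=u-Ue_3,\qquad \rho(x):=|x'|+|x_3|^{1/3}.
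\]
The function $\rho$ satisfies the triangle inequality, and $\{\rho<R\}$ has volume $cR^5$. A vector field is axisymmetric if its cylindrical components $u_r,u_\theta,u_3$ do not depend on the angle $\theta$.

\begin{dfn}
For a vector field $\phi$, let $\cN(\phi):=\cL(\phi)+\cB(\phi)$, where
\[
\cL(\phi):=\int_D\big(\nabla u:\nabla\phi+\Omega\,(e_3\times u)\cdot\phi\big)\dd x,\qquad
\cB(\phi):=\int_D(v\cdot\nabla u)\cdot\phi\dd x .
\]
A \emph{D-solution} of \eqref{NSC} is a solenoidal field $u\in L^6(\R^3)$ such that $\nabla u\in L^2(\R^3)$, $u=Ue_3$ on $K$, and $\cN(\phi)=0$ for all solenoidal $\phi\in C_c^\infty(D)$.
\end{dfn}

The Coriolis term is skew-symmetric and of order zero. Hence Leray's construction gives a D-solution for all $\Omega$ and $U$, and an axisymmetric one if $K$ is axisymmetric. By the regularity theory of the Stokes system, every D-solution and its pressure are smooth on $\overline D$; see \cite{Ga} for both methods. The force exerted by the body on the fluid is
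\[
F:=\int_{\partial K}(\partial_nu-pn)\dd S,
\]
where $n$ is the outer normal of $D$, and $F_3$ is the \emph{drag}. Integration by parts shows that
\begin{equation}\label{force}
\cN(\phi)=F\cdot c
\end{equation}
for every compactly supported solenoidal $\phi\in H^1(\R^3)$ which equals a constant vector $c$ on $K$.

\begin{dfn}
For $x_3\ne0$ and $c\in\R^3$, we set
\begin{equation}\label{E}
E(x)c:=\frac1{8\pi^2\Omega}\int_{\R^2}e^{ix'\cdot\xi'-|x_3||\xi'|^3/\Omega}
\Big(|\xi'|c-\frac{\xi'\cdot c}{|\xi'|}\xi'-i\sgn(x_3)\,\xi'\times c\Big)\dd\xi' .
\end{equation}
For $a>0$, let $\psi_a(x'):=\frac2\pi(a^2-|x'|^2)_+^{1/2}$. The \emph{Taylor column} of radius $a$ is the field
\[
V_*(x',z):=\big(\sgn(z)\,\nabla^\perp e^{-|z|\Lambda^3}\psi_a,\ \Lambda e^{-|z|\Lambda^3}\psi_a\big).
\]
\end{dfn}

The field $V_*$ is the formal solution of \cite{MS}, written with fractional powers. Our first theorem holds for all bodies and all rotation speeds.

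\begin{thm}\label{thm1}
Let $\Omega>0$ and $U\in\R$. Every D-solution of \eqref{NSC} belongs to $H^1(\R^3)$ and satisfies
\begin{equation}\label{energy}
\|\nabla u\|_{L^2}^2=UF_3 .
\end{equation}
As $|x|\to\infty$, we have $u(x)=O(\rho(x)^{-3})$ and
\begin{equation}\label{far}
u(x)=E(x)F+O(\rho(x)^{-4}).
\end{equation}
In particular, $u\equiv0$ if $K=\emptyset$ or $U=0$.
\end{thm}

We call $K$ a \emph{body of revolution of radius $a$} if it is invariant under rotations about the $x_3$-axis and its interior projects onto the disc $\{|x'|<a\}$. Neither convexity nor fore-and-aft symmetry is required.

\begin{thm}\label{thm2}
Let $K$ be a body of revolution of radius $a$. Let $u_k$ be D-solutions of \eqref{NSC} with parameters $\Omega_k\to\infty$ and $U_k>0$, and let $F_{k,3}$ be their drags. Assume one of the following conditions.
\begin{enumerate}
\item[(a)] $U_k\to0$.
\item[(b)] The sequence $U_k$ is bounded and each $u_k$ is axisymmetric.
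\end{enumerate}
Then
\begin{equation}\label{law}
\lim_{k\to\infty}\frac{F_{k,3}}{U_k\Omega_k}=\frac83\,a^3 .
\end{equation}
Moreover, $V_k(x',z):=U_k^{-1}u_k(x',\Omega_kz)$ converges to $V_*$ weakly in $L^2_{\rm loc}(\R^3)$, and $\nabla'V_k\to\nabla'V_*$ strongly in $L^2(\R^3)$.
\end{thm}

\begin{rem}
\begin{enumerate}
\item In physical units, \eqref{law} is \eqref{Stew}. The leading term depends on the body only through $a$, and not at all on the viscosity.
\item On the axis, \eqref{far} gives
\[
u_3(0,x_3)=\frac{F_3}{12\pi|x_3|}+O(|x_3|^{-4/3}).
\]
If $K\ne\emptyset$ and $U\neq0$, then $F_3\ne0$ by \eqref{energy}. The decay rate is then sharp, and the column extends both upstream and downstream.
\item The slow mode gives $x_3$ the weight three, so that space has dimension five at large scales. This is why a finite Dirichlet integral suffices in Theorem~\ref{thm1}. The constants there depend on $\Omega$, and nothing follows for $\Omega=0$.
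\item We construct no boundary layer. The minimal singularity hypothesis is replaced by a bound on the dissipation (Proposition~\ref{apriori}), which excludes a source on the edge of the column.
\item We prove neither uniqueness nor a rate in \eqref{law}. Theorem~\ref{thm2} does not cover non-axisymmetric solutions at a fixed Reynolds number, should they exist.
\end{enumerate}
\end{rem}

Section~\ref{sec2} contains a representation formula for D-solutions, estimates that are uniform in $\Omega$, and the solution of the limit problem. The two theorems are deduced from these in Section~\ref{sec3}.

\section{Preliminaries}\label{sec2}

\subsection{Explicit formula for D-solutions}\label{ss1}
In this subsection $\Omega>0$ and $U\in\R$ are fixed, and constants may depend on them. Let $\alpha(\xi):=|\xi|^2-iU\xi_3$, and define the polynomials
\[
Q(\xi):=\alpha^2|\xi|^2+\Omega^2\xi_3^2,\qquad
P(\xi)c:=\alpha\big(|\xi|^2c-(\xi\cdot c)\xi\big)-\Omega\xi_3\,\xi\times c .
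\]
Since $Q$ is the product of the two factors $|\xi|^3-i\xi_3(U|\xi|\pm\Omega)$, we have $|Q|\ge|\xi|^6$ everywhere, and $|Q|\ge|\xi|^6+\Omega^2\xi_3^2/4$ near the origin. Thus
\begin{equation}\label{Qlow}
|Q(\xi)|\ge c\,\rho(\xi)^6\quad\text{on bounded sets}.
\end{equation}
We set $G:=\mathcal F^{-1}[P/Q]$, where $\mathcal F^{-1}$ carries the factor $(2\pi)^{-3}$. For $U=0$ this is the multiplier used in \cite{KY,Ok}.

\begin{lem}\label{kernel}
For $|x|\le1$ we have $|G|\le C|x|^{-1}$ and $|\nabla G|\le C|x|^{-2}$. For $|x|\ge1$,
\[
|G|\le C\rho^{-3},\qquad |\nabla G|+|G-E|\le C\rho^{-4}.
\]
In particular, $G\in L^s(\R^3)$ for $5/3<s<3$, and $\nabla G\in L^{4/3}(\R^3)$.
\end{lem}

\begin{proof}
For $\ell=1,2$, let $S_\ell$ be the class of $g\in C^\infty(\R^3\setminus\{0\})$ with
\[
|\partial^\gamma g(\xi)|\le C_\gamma\,\rho(\xi)^{-\ell-\gamma_1-\gamma_2-3\gamma_3}\quad\text{for all }\gamma .
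\]
Decompose $g\in S_\ell$ by a partition of unity adapted to the dilations $\xi\mapsto(2^l\xi',2^{3l}\xi_3)$, $l\in\mathbb Z$. After rescaling and integrating by parts, the inverse transform of the $l$-th piece is bounded by $C2^{l(5-\ell)}(1+2^l\rho(x))^{-6}$. Summation gives
\begin{equation}\label{mult}
|\mathcal F^{-1}g(x)|\le C\rho(x)^{\ell-5}.
\end{equation}

Give $\xi_1,\xi_2$ the weight one and $\xi_3$ the weight three. The parts of $Q$ and $P$ of lowest weight are
\[
Q_0=|\xi'|^6+\Omega^2\xi_3^2,\qquad
P_0c=|\xi'|^2\big(|\xi'|^2c-(\xi'\cdot c)\xi'\big)-\Omega\xi_3\,\xi'\times c ,
\]
of weights six and four. We have
\[
\frac1{2\pi}\int_\R\frac{e^{ix_3\xi_3}}{Q_0}\dd\xi_3=\frac{e^{-|x_3||\xi'|^3/\Omega}}{2\Omega|\xi'|^3}.
\]
This identity and its $x_3$-derivative show that $\mathcal F^{-1}[P_0/Q_0]=E$.

Let $\chi\in C_c^\infty(\R^3)$ equal one for $|\xi|\le\Omega^{1/2}$. By \eqref{Qlow}, we have $\chi P/Q\in S_2$ and $\xi_i\chi P/Q\in S_1$. Every monomial of $PQ_0-P_0Q$ has weight at least eleven, and $(1-\chi)P_0/Q_0\in S_1$. Therefore $\chi P/Q-P_0/Q_0\in S_1$. By \eqref{mult}, the smooth function $\mathcal F^{-1}[\chi P/Q]$ satisfies all the estimates claimed for $G$.

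The remaining part $(1-\chi)P/Q$ is a classical symbol of order $-2$. Its kernel and the gradient of its kernel are $O(|x|^{-1})$ and $O(|x|^{-2})$ at the origin, and decay rapidly at infinity.
\end{proof}

The bootstrap in the next proof follows the pattern known for the Oseen system \cite{Ba,Ga}.

\begin{prop}\label{rep}
Let $u$ be a D-solution, and let $f$ be the measure $(\partial_nu-pn)\dd S$ on $\partial K$. Then
\begin{equation}\label{repr}
u=G*f-G*(u\cdot\nabla u).
\end{equation}
Moreover, $u\in H^1\cap L^\infty$, identity \eqref{force} holds without the assumption of compact support, and \eqref{energy} holds.
\end{prop}

\begin{proof}
Extend $p$ by zero to $K$, and put $\mathcal A:=-\Delta-U\partial_3$ and $g:=f-u\cdot\nabla u$. Since $\nabla u$ and $e_3\times u$ vanish in the interior of $K$,
\[
\mathcal Au+\Omega\,e_3\times u+\nabla p=g\quad\text{in }\mathcal D'(\R^3).
\]
As $\curl(e_3\times u)=-\partial_3u$, we get $(\mathcal A\curl-\Omega\partial_3)u=\curl g$. Applying $\mathcal A\curl+\Omega\partial_3$ yields $Q(-i\nabla)u=P(-i\nabla)g$.

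The density of $f$ is bounded. By Lemma~\ref{kernel}, $G*f$ is bounded and is $O(\rho^{-3})$, so it lies in $L^2\cap L^\infty$. Since $u\cdot\nabla u\in L^{3/2}$ and $G\in L^2$, it follows that $G*g\in L^6$. The difference $u-G*g$ is annihilated by $Q(-i\nabla)$, and $Q$ vanishes only at the origin. Hence the difference is a polynomial in $L^6$, and \eqref{repr} follows.

We now apply Young's inequality to \eqref{repr}. Since $G\in L^{12/7}$ and $\nabla u\in L^2$,
\[
u\in L^q\ \Longrightarrow\ u\in L^s,\qquad \frac1s=\frac7{12}+\frac12+\frac1q-1=\frac1q+\frac1{12},
\]
for $q=6,4,3,12/5$. Thus $u\in L^2$. Using $G\in L^{12/5}$ instead, we obtain first $u\in L^{12}$ and then $u\in L^\infty$.

It follows that $\cN$ is continuous on $H^1$. The solenoidal fields in $C_c^\infty(D)$ are dense among the solenoidal fields in $H_0^1(D)$; see \cite[Section~III.4]{Ga}. So \eqref{force} extends as claimed. The choice $\phi=u$ gives \eqref{energy}, because the Coriolis and convective terms of $\cN(u)$ vanish.
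\end{proof}

\subsection{Estimates for D-solutions}\label{ss2}
For the rest of Section~\ref{sec2}, $K$ is a body of revolution of radius $a$, we have $0<U\le U_0$, and $u$ is a D-solution, not necessarily axisymmetric. We put
\[
J:=\|\nabla u\|_{L^2},\qquad j:=\Omega^{-1/2}J .
\]
All statements are for sufficiently large $\Omega$. The threshold for $\Omega$ and the constants depend only on $K$, $U_0$ and the test functions involved.

Let $d(x):=\operatorname{dist}(x,K)$, $\delta:=\Omega^{-1/2}$ and $D_\delta:=\{0<d<\delta\}$. Then $|D_\delta|\le C\delta$, and Hardy's inequality reads
\begin{equation}\label{hardy}
\|h/d\|_{L^2(D_\delta)}\le C\|\nabla h\|_{L^2}\quad\text{if }h\in H^1_{\rm loc}(\R^3)\text{ vanishes on }K .
\end{equation}
A first, rough bound comes from Hopf's extension of the boundary data~\cite{Ho}, placed in the layer $D_\delta$.

\begin{lem}\label{hopf}
We have $J\le C\Omega^{3/4}$.
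\end{lem}

\begin{proof}
Given $\varepsilon\in(0,1)$, choose a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ near $0$, $\chi=0$ on $[1,\infty)$ and $|s\chi'(s)|\le\varepsilon$. Let
\[
b:=\curl\big(\tfrac12\chi(d/\delta)\,e_3\times x\big).
\]
Then $b=e_3$ near $K$, and $b=0$ outside $K\cup D_\delta$. In $D_\delta$,
\[
|b|\le C(\varepsilon+\delta)/d,\qquad |b|\le C_\varepsilon\delta^{-1},\qquad|\nabla b|\le C_\varepsilon\delta^{-2}.
\]
By Proposition~\ref{rep}, the field $h:=u-Ub$ satisfies $\cN(h)=0$, that is,
\[
\|\nabla h\|_{L^2}^2=-U\int_D\nabla b:\nabla h-\Omega U\int_D(e_3\times b)\cdot h+U\int_D(v\cdot\nabla h)\cdot b .
\]
Inserting $v=h+U(b-e_3)$ and using \eqref{hardy}, we find
\[
\|\nabla h\|_{L^2}\le C_\varepsilon\delta^{-3/2}+C\Omega\delta^{1/2}+C(\varepsilon+\delta)\|\nabla h\|_{L^2}.
\]
We fix $\varepsilon$ small and absorb the last term. Since $\delta^{-3/2}=\Omega\delta^{1/2}=\Omega^{3/4}$, the lemma follows.
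\end{proof}

The Dirichlet integral alone does not control horizontal averages of $u$ well enough on a long cylinder. We estimate them by viewing the vorticity equation as an evolution in $x_3$. Fix an axisymmetric $\varphi\in C_c^\infty(\{x\in\R^3:|x'|>a\})$ with integral one. For $R=1,2,4,\dots$ and $t\in\R$, define
\[
m_R(t):=R^{-3}\int_{\R^3} u(x)\,\varphi\Big(\frac{x-te_3}R\Big)\dd x,\qquad
\kappa_R(x'):=R^{-2}\int_\R\varphi\Big(\frac{x'}R,s\Big)\dd s .
\]
For $A,L\ge1$, let $Z_{A,L}:=\{|x'|<A,\ |x_3|<AL\}$.

\begin{lem}\label{means}
We have
\begin{align}
\|m_R\|_{L^\infty(\R)}&\le CR^{-1}j(1+j),\label{mR}\\
\|u\|_{L^2(Z_{A,L})}^2&\le C_A\big(J^2+Lj^2(1+j)^2\big).\label{L2}
\end{align}
\end{lem}

\begin{proof}
Since $u\in L^6$, we have $\|m_R\|_{L^\infty}\to0$ as $R\to\infty$, and $M:=\sup_R\|m_R\|_{L^\infty}$ is finite. Let $\supp\varphi\subset\{|x|<A_0\}$. Let $B$ be the ball with center $te_3$ and radius $2A_0R$, and put $g_R(t):=R^{-1/2}\|\nabla u\|_{L^2(B)}$. Fubini's theorem and Poincar\'e's inequality give
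\[
\|g_R\|_{L^2(\R)}\le CJ,\qquad \|u-m_R(t)\|_{L^2(B)}\le CR^{3/2}g_R(t).
\]
Hence $\mu:=m_R-m_{2R}$ satisfies $|\mu|\le\min\{Cg_R,2M\}$.

The weights that define $m_R$ and $m_{2R}$ are supported in $B\cap D$, where
\[
\Omega\,\partial_3u=\curl(-\Delta u+v\cdot\nabla u).
\]
Moving derivatives onto the weights, we obtain
\begin{align*}
\Omega|\mu'|&\le CR^{-5}\|\nabla u\|_{L^1(B)}+CR^{-4}\|v\|_{L^2(B)}\|\nabla u\|_{L^2(B)}\\
&\le CR^{-2}g_R\,(1+M+g_R).
\end{align*}
The two bounds on $\mu$ now give $\Omega|\mu||\mu'|\le CR^{-2}(1+M)g_R^2$. As $\mu\in L^2(\R)$,
\[
\|\mu\|_{L^\infty}^2\le2\int_\R|\mu||\mu'|\dd t\le CR^{-2}j^2(1+M).
\]
Summing over the scales $R,2R,4R,\dots$ yields $\|m_R\|_{L^\infty}\le CR^{-1}j(1+M)^{1/2}$. In particular $M^2\le Cj^2(1+M)$. Thus $1+M\le C(1+j)^2$, and \eqref{mR} follows.

To prove \eqref{L2}, cover $Z_{A,L}$ by at most $C_AL$ balls of radius $A+A_0+1$ with centers $te_3$, $t\in\mathbb Z$. These balls have bounded overlap. In each of them, apply Poincar\'e's inequality to $u-m_1(t)$ and use \eqref{mR}.
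\end{proof}

\subsection{Estimates for columnar test fields}\label{ss3}
We introduce the stretched unknowns
\[
V(x',z):=U^{-1}u(x',\Omega z),\qquad W:=V_3,\qquad \zeta:=\nabla^\perp\cdot V_h .
\]
By \eqref{energy},
\begin{equation}\label{scaled}
\|\nabla'V\|_{L^2}^2\le\frac{J^2}{U^2\Omega}=\frac{F_3}{U\Omega}.
\end{equation}
In the variables $(x',z)$ the body collapses onto the disc $\Sigma:=\{|x'|\le a\}\times\{0\}$. For axisymmetric functions $\tau,\sigma\in C_c^\infty(\R^3)$ and $L\ge1$, consider the solenoidal fields
\begin{align*}
\Phi_\tau^L(x)&:=(-L^{-1}\nabla'\partial_z\tau,\ \Delta'\tau)(x',x_3/L),\\
\Psi_\sigma(x)&:=(\nabla^\perp\sigma,\ 0)(x',x_3/\Omega).
\end{align*}
We use three kinds of test fields.
\begin{enumerate}
\item[(T1)] $\phi=\Phi_\tau^\Omega$, where $\tau=c|x'|^2/4$ near $\Sigma$ and $c\in\{0,1\}$.
\item[(T2)] $\phi=\Psi_\sigma$, where $\sigma=0$ near $\Sigma$.
\item[(T3)] $\phi=\mathbf 1_{\{\pm(x_3-t)>0\}}\Psi_\sigma$, where $\sigma=\sigma_1(x')\sigma_2(z)$, $\sigma_2=1$ near $0$, and $\supp\sigma_1\times\{t\}$ lies in the interior of $K$.
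\end{enumerate}
A field of type (T3) jumps only inside the body, so it is smooth on $\overline D$. In each case we fix $A$ such that $\phi$ is supported in $Z_{A,\Omega}$.

\begin{lem}\label{linear}
In the cases (T1), (T2) and (T3) we have, respectively,
\begin{equation}\label{values}
\cN(\phi)=cF_3,\qquad \cN(\phi)=0,\qquad |\cN(\phi)|\le C\Omega^{1/4}J .
\end{equation}
Moreover, $|\cL(\phi)-U\Omega I|\le C\Omega^{-1/2}J$, where, respectively,
\begin{align*}
I&=\int_{\R^3}(\nabla'W\cdot\nabla'\Delta'\tau-\zeta\,\partial_z\tau)\dd x'\dd z,\\
I&=\int_{\R^3}(\zeta\,\Delta'\sigma-W\partial_z\sigma)\dd x'\dd z,\\
I&=\int_{\{\pm(z-t/\Omega)>0\}}(\zeta\,\Delta'\sigma-W\partial_z\sigma)\dd x'\dd z\mp\int_{\R^2}\sigma_1\dd x' .
\end{align*}
\end{lem}

\begin{proof}
In the first two cases $\phi$ equals $ce_3$ or $0$ on $K$, and \eqref{force} applies. In case (T3), the field $\min\{1,d/\delta\}\phi$ is Lipschitz and vanishes on $K$. It is axisymmetric and parallel to $e_\theta$, hence solenoidal. Therefore $\cN(\phi)=\cN((1-d/\delta)_+\phi)$. We have $e_3\times u=e_3\times v$, and $\|v\|_{L^2(D_\delta)}\le C\delta J$ by \eqref{hardy}. Together with Lemma~\ref{hopf}, this gives
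\[
|\cN(\phi)|\le C\big(\delta^{-1/2}J+\Omega\delta^{3/2}J+\delta J^2\big)\le C\Omega^{1/4}J .
\]

Since $\nabla u$ and $e_3\times u$ vanish inside $K$, we may compute $\cL(\phi)$ by integrating over $\R^3$, or over the half-space in case (T3). The viscous terms that contain $\partial_3\phi$ or the horizontal part of $\Phi_\tau^\Omega$ carry a factor $\Omega^{-1}$ on a set of volume $O(\Omega)$. They contribute $O(\Omega^{-1/2}J)$. The other terms give $U\Omega I$ after the change of variables $x_3=\Omega z$. Indeed, for $g\in C_c^\infty(\R^2)$ we have on each horizontal plane
\begin{gather*}
\int\nabla'u_h:\nabla'\nabla^\perp g=\int(\nabla^\perp\cdot u_h)\Delta'g,\qquad
\int(e_3\times u)\cdot\nabla'g=\int(\nabla^\perp\cdot u_h)\,g,\\
(e_3\times u)\cdot\nabla^\perp g=u_h\cdot\nabla'g .
\end{gather*}
For $\tilde\sigma(x):=\sigma(x',x_3/\Omega)$, incompressibility gives $\int u_h\cdot\nabla'\tilde\sigma=-\int u_3\partial_3\tilde\sigma$ in case (T2). In case (T3), $u_3=U$ on $\supp\sigma_1\times\{t\}$, so that
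\[
\int_{\{\pm(x_3-t)>0\}}\big(u_h\cdot\nabla'\tilde\sigma+u_3\partial_3\tilde\sigma\big)\dd x=\mp U\int_{\R^2}\sigma_1\dd x'. \qedhere
\]
\end{proof}

At a fixed Reynolds number, the convective term has the same scaling as the terms in $I$. For axisymmetric flows its main part contains the factor $u_r$, and we gain smallness by using the equation a second time.

\begin{lem}\label{convective}
Let $\phi$ be of type (T1), (T2) or (T3). Then
\begin{equation}\label{B1}
|\cB(\phi)|\le C\big(\|u\|^2_{L^2(Z_{A,\Omega})}+U^2\big).
\end{equation}
The same bound holds for $\Phi_\tau^L$, $L\geq 1$, with $Z_{A,L}$ in place of $Z_{A,\Omega}$. If $u$ is axisymmetric, then
\begin{equation}\label{B2}
|\cB(\phi)|\le C\big(\Omega^{-1/12}J^2+U^2\big).
\end{equation}
\end{lem}

\begin{proof}
As $v=0$ on $\partial K$, we have $\cB(\phi)=-\int_D(v\cdot\nabla\phi)\cdot u$. Put $L=\Omega$ for the fields (T1)--(T3). Since $|\nabla\phi|\le C$ and $|\partial_3\phi|\le C/L$, the integrand is at most $C(|u|^2+U^2/L)$. This proves \eqref{B1}.

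Now let $u$ be axisymmetric, and write $Z=Z_{A,\Omega}$. The inequalities of H\"older and Sobolev give
\begin{equation}\label{holder}
\|u\|_{L^2(Z)}\le C\Omega^{1/3}J,\qquad \|u\|_{L^3(Z)}\le C\Omega^{1/6}J .
\end{equation}
The terms of $(v\cdot\nabla\phi)\cdot u$ that contain $\partial_3\phi$ or the horizontal part of $\Phi^\Omega_\tau$ therefore contribute at most
\[
C\Omega^{-1}\int_Z(|u|^2+U^2)\le C(\Omega^{-1/3}J^2+U^2).
\]
We claim that the remaining term has the form $(e_3\times u)\cdot Y$, where $Y$ is axisymmetric and parallel to $e_\theta$. Note that $(e_3\times u)\cdot e_\theta=u_r$. In case (T1) the remaining term is $u_ru_3\,\partial_r\phi_3$, and we take $Y:=u_3\nabla^\perp\phi_3$. In the other cases $\phi=g\,e_3\times x$ in $D$, where $g$ is axisymmetric, smooth on $\overline D$, and has derivatives bounded uniformly in $\Omega$. The remaining term is
\[
(u_h\cdot\nabla'\phi)\cdot u=u_r\,(r\partial_rg)\,u_\theta+g\,(e_3\times u)\cdot u=u_r\,(r\partial_rg)\,u_\theta ,
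\]
and we take $Y:=(r\partial_rg)\,u_\theta e_\theta$.

In all cases $Y$ vanishes on $K$, because $\phi_3$ is constant near $K$ and $u_\theta=0$ on $K$. It is solenoidal and supported in $Z$. Since $|\nabla(u_\theta e_\theta)|\le|\nabla u|$ for axisymmetric fields, we have $|Y|\le C|u|$ and $|\nabla Y|\le C(|u|+|\nabla u|)$. Thus $\cN(Y)=0$ by \eqref{force}. Using \eqref{holder} and Lemma~\ref{hopf}, we conclude that
\begin{align*}
\Omega\Big|\int_D(e_3\times u)\cdot Y\Big|
&\le J\|\nabla Y\|_{L^2}+UJ\|Y\|_{L^2}+J\|u\|_{L^6}\|Y\|_{L^3}\\
&\le C\big(\Omega^{1/3}J^2+\Omega^{1/6}J^3\big)\le C\Omega^{11/12}J^2 .
\end{align*}
This proves \eqref{B2}.
\end{proof}

We can now improve Lemma~\ref{hopf} to the correct order.

\begin{prop}\label{apriori}
There is $U_1>0$, depending only on $K$ and $U_0$, with the following property. If $U\le U_1$, or if $u$ is axisymmetric, then $J\le CU\Omega^{1/2}$.
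\end{prop}

\begin{proof}
Fix $\tau$ as in (T1) with $c=1$. For large $L$ we have $\Phi_\tau^L=e_3$ on $K$, so $J^2=U\cN(\Phi_\tau^L)$ by \eqref{force} and \eqref{energy}. The Coriolis term of $\cL(\Phi_\tau^L)$ equals
\[
-\Omega L^{-1}\int_{\R^3}(\nabla^\perp\cdot u_h)\,(\partial_z\tau)(x',x_3/L)\dd x .
\]
Consequently,
\begin{equation}\label{basic}
J^2\le CU\big(L^{1/2}+\Omega L^{-1/2}\big)J+U|\cB(\Phi_\tau^L)| .
\end{equation}
If $u$ is axisymmetric, we take $L=\Omega$ and use \eqref{B2}. The term $\Omega^{-1/12}J^2$ is absorbed for large $\Omega$, and the claim follows.

In general we take $L:=\Omega/(1+j)^2$. This is large, since $L\ge c\Omega^{1/2}$ by Lemma~\ref{hopf}. With this choice, \eqref{L2} gives $\|u\|^2_{L^2(Z_{A,L})}\le CJ^2$, and $\Omega L^{-1/2}=\Omega^{1/2}+J$. By \eqref{B1} and \eqref{basic},
\[
J^2\le CU\big(\Omega^{1/2}J+J^2+U^2\big).
\]
The claim follows when $CU\le1/2$.
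\end{proof}

\subsection{Explicit formula for the limit problem}\label{ss4}
We use Getoor's formula~\cite{Ge}, which in the plane states that
\begin{equation}\label{getoor}
\Lambda\psi_a=1\quad\text{in }\{|x'|<a\}.
\end{equation}
The Fourier transform of $\psi_a$ is $O(|\xi'|^{-2})$ at infinity, so $\psi_a\in H^{1/2}(\R^2)$. By dilation and mollification, each element of $H^{1/2}(\R^2)$ supported in $\{|x'|\le a\}$ is an $H^{1/2}$-limit of functions in $C_c^\infty(\{|x'|<a\})$. Testing with such functions shows that $\psi_a$ is the only such element which satisfies \eqref{getoor}, and that
\[
\|\Lambda^{1/2}\psi_a\|_{L^2}^2=\int_{\R^2}\psi_a\dd x'=\frac43a^3 .
\]
Let $W_*$ and $\zeta_*$ be the third component and the vertical vorticity of $V_*$. Then $\zeta_*=-\sgn(z)\Lambda^2e^{-|z|\Lambda^3}\psi_a$, and Plancherel's theorem gives
\begin{equation}\label{norm}
\|\nabla'V_*\|_{L^2}^2=\|\nabla'W_*\|_{L^2}^2+\|\zeta_*\|_{L^2}^2=2\|\Lambda^{1/2}\psi_a\|_{L^2}^2=\frac83a^3 .
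\end{equation}

\begin{prop}\label{limit}
Let $W\in L^2_{\rm loc}(\R^3)$ and $\zeta\in L^2(\R^3)$ be axisymmetric functions with $\nabla'W\in L^2(\R^3)$. Assume the following.
\begin{enumerate}
\item[(i)] $\partial_zW+\Delta'\zeta=0$ and $\partial_z\zeta-(\Delta')^2W=0$ in $\mathcal D'(\R^3\setminus\Sigma)$.
\item[(ii)] If $\sigma=\sigma_1(x')\sigma_2(z)$, where $\sigma_1\in C_c^\infty(\{|x'|<a\})$ is radial and $\sigma_2\in C_c^\infty(\R)$ equals one near $0$, then
\[
\int_{\{\pm z>0\}}(\zeta\,\Delta'\sigma-W\partial_z\sigma)=\pm\int_{\R^2}\sigma_1 .
\]
\item[(iii)] For almost every $z$, $\int W(x',z)\kappa_R(x')\dd x'\to0$ as $R\to\infty$.
\end{enumerate}
Then $W=W_*$ and $\zeta=\zeta_*$. Moreover,
\begin{equation}\label{source}
\partial_z\zeta-(\Delta')^2W=2\Delta'\psi_a\otimes\delta_{z=0}\quad\text{in }\mathcal D'(\R^3).
\end{equation}
\end{prop}

\begin{proof}
Define $X:=-\Lambda^{-1}\nabla'\cdot(\nabla'W)\in L^2(\R^3)$ by Riesz transforms, so that $\nabla'W=\nabla'\Lambda^{-1}X$. After a Fourier transform in $x'$, condition (i) gives
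\[
\partial_z(\widehat X\pm\widehat\zeta\,)=\pm|\xi'|^3(\widehat X\pm\widehat\zeta\,)\qquad\text{for }z\ne0,\ \xi'\ne0 .
\]
Square integrability excludes the growing exponentials. Hence there are radial functions $\psi_\pm$ such that
\[
X=\mp\zeta=\Lambda^2e^{-|z|\Lambda^3}\psi_\pm\quad\text{for }\pm z>0 .
\]
They satisfy $\|\Lambda^{1/2}\psi_\pm\|^2_{L^2}=2\|X\|^2_{L^2(\{\pm z>0\})}$, so $\psi_\pm\in\dot H^{1/2}(\R^2)\subset L^4(\R^2)$.

The difference $W-\Lambda e^{-|z|\Lambda^3}\psi_\pm$ depends only on $z$. Since $\|\kappa_R\|_{\dot H^{1/2}}=CR^{-3/2}$, condition (iii) shows that it vanishes. Thus $W$ and $\zeta$ have one-sided limits at $z=0$ in $\mathcal S'(\R^2)$, and in $\mathcal D'(\R^3)$ we have
\begin{equation}\label{jumps}
\begin{split}
\partial_zW+\Delta'\zeta&=\Lambda(\psi_+-\psi_-)\otimes\delta_{z=0},\\
\partial_z\zeta-(\Delta')^2W&=\Delta'(\psi_++\psi_-)\otimes\delta_{z=0}.
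\end{split}
\end{equation}
Integration by parts shows that the left-hand side in (ii) equals $\pm\langle\Lambda\psi_\pm,\sigma_1\rangle$. Since $\psi_\pm$ are radial, we get $\Lambda\psi_\pm=1$ in $\{|x'|<a\}$.

By this and (i), the first right-hand side in \eqref{jumps} is supported on the circle $\{|x'|=a,\ z=0\}$. It belongs to $H^{-1}(\R^3)$ by the trace theorem, because $\Lambda(\psi_+-\psi_-)\in H^{-1/2}(\R^2)$. A circle has zero capacity in $\R^3$, so test functions that vanish near it are dense in $H^1(\R^3)$. Therefore this distribution is zero, and $\psi_+=\psi_-=:\psi$.

By (i) and the second identity in \eqref{jumps}, $\psi$ is harmonic in $\{|x'|>a\}$. It is radial and lies in $L^4$, so it vanishes there. The uniqueness statement after \eqref{getoor} gives $\psi=\psi_a$, and all assertions follow.
\end{proof}

\section{Proof of Theorems}\label{sec3}

\subsection{Proof of Theorem~\ref{thm1}}
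Proposition~\ref{rep} gives $u\in H^1\cap L^\infty$ and \eqref{energy}. If $K=\emptyset$ or $U=0$, the right-hand side of \eqref{energy} is zero, so $u\equiv0$.

It remains to prove the pointwise statements. Since $u\otimes u\in L^1\cap L^\infty$, we may integrate by parts in \eqref{repr} and write
\[
u=G*f-w,\qquad w:=\sum_{i=1}^3\partial_iG*(u_iu).
\]
The measure $f$ has compact support and total mass $F$. By Lemma~\ref{kernel} and the mean value theorem,
\begin{equation}\label{Gf}
G*f=O(\rho^{-3}),\qquad G*f=EF+O(\rho^{-4}).
\end{equation}
Let $R$ be large and $\rho(x)\ge2R$. We split the integral for $w(x)$ at $\rho(y)=R$. For $\rho(y)<R$ we have $\rho(x-y)>R$, and therefore
\begin{equation}\label{w}
|w(x)|\le CR^{-4}\|u\|_{L^2}^2+C\|\nabla G\|_{L^{4/3}}\big\||u|^2\big\|_{L^4(\{\rho\ge R\})}.
\end{equation}
Put $M(R):=\sup_{\rho\ge R}|u|$. By \eqref{Gf} and \eqref{w},
\[
M(2R)\le CR^{-3}+C\|u\|_{L^4(\{\rho\ge R\})}M(R).
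\]
Since $u\in L^4$, the coefficient of $M(R)$ is at most $1/16$ for large $R$. Then $(2R)^3M(2R)\le C+\frac12R^3M(R)$, and iteration gives $u=O(\rho^{-3})$.

The last norm in \eqref{w} is now $O(R^{-6+5/4})$. Hence $w=O(\rho^{-4})$, and \eqref{far} follows from \eqref{Gf}. \qed

\subsection{Proof of Theorem~\ref{thm2}}
Let $U_0:=\sup_kU_k$, and attach the index $k$ to the quantities of Section~\ref{sec2}. It suffices to show that every subsequence has a further subsequence along which the conclusions hold.

Under either (a) or (b), Proposition~\ref{apriori} gives
\begin{equation}\label{Jk}
J_k\le CU_k\Omega_k^{1/2}
\end{equation}
for large $k$. Thus $j_k\le CU_k$, and Lemma~\ref{means} yields
\begin{equation}\label{bounds}
\|u_k\|_{L^2(Z_{A,\Omega_k})}^2\le C_AU_k^2\Omega_k,\qquad
\|m_{R,k}\|_{L^\infty}\le CU_k/R .
\end{equation}
By \eqref{scaled}, \eqref{Jk} and \eqref{bounds}, we may assume that $V_k\rightharpoonup V$ in $L^2_{\rm loc}$ and $\nabla'V_k\rightharpoonup\nabla'V$ in $L^2$. We write $W$ and $\zeta$ for the third component and the vertical vorticity of the limit $V$.

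For fixed $R$, we have
\[
U_k^{-1}m_{R,k}(\Omega_kz)=R^{-2}\int_{\R^3}V_k\Big(x',z+\frac{Rs}{\Omega_k}\Big)\varphi\Big(\frac{x'}R,s\Big)\dd x'\dd s .
\]
The right-hand side converges in $\mathcal D'(\R)$ to $\int V(x',z)\kappa_R(x')\dd x'$. By \eqref{bounds},
\begin{equation}\label{normal}
\Big|\int_{\R^2}V(x',z)\kappa_R(x')\dd x'\Big|\le\frac CR\quad\text{for almost every }z .
\end{equation}

Next we pass to the limit in the equations. Let $\phi_k$ be test fields of type (T1), (T2) or (T3), built from a fixed $\tau$ or $\sigma$. Then
\[
\frac{\cB_k(\phi_k)}{U_k\Omega_k}\to0 .
\]
Indeed, in case (a) this quotient is $O(U_k)$ by \eqref{B1} and \eqref{bounds}. In case (b) it is $O(\Omega_k^{-1/12})$ by \eqref{B2} and \eqref{Jk}. The error terms $\Omega_k^{1/4}J_k$ and $\Omega_k^{-1/2}J_k$ in Lemma~\ref{linear} are also $o(U_k\Omega_k)$.

Let $\overline W$ and $\overline\zeta$ be the averages of $W$ and $\zeta$ over rotations about the axis. Since $\tau$ and $\sigma$ are axisymmetric, the limits of the integrals $I$ in Lemma~\ref{linear} are unchanged when $(W,\zeta)$ is replaced by $(\overline W,\overline\zeta)$. We check the hypotheses of Proposition~\ref{limit} for this pair.

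The fields (T2), and (T1) with $c=0$, give the equations in (i) for axisymmetric test functions. By averaging, they hold for all test functions. The fields (T3) give (ii) when $\supp\sigma_1\times\{t\}$ lies in the interior of $K$ for some $t$. Every radius in $[0,a)$ occurs at an interior point of $K$, so a radial partition of unity gives (ii) in general. Finally, (iii) follows from \eqref{normal}, since $\kappa_R$ is radial. We conclude that
\[
\overline W=W_*,\qquad\overline\zeta=\zeta_* .
\]

Now take a field of type (T1) with $c=1$. Then $\Delta'\tau=1$ on $\Sigma$. By Lemma~\ref{linear} and \eqref{source},
\begin{align*}
\lim_{k\to\infty}\frac{F_{k,3}}{U_k\Omega_k}
&=\int_{\R^3}\big(\nabla'W_*\cdot\nabla'\Delta'\tau-\zeta_*\partial_z\tau\big)
=\big\langle\partial_z\zeta_*-(\Delta')^2W_*,\tau\big\rangle\\
&=2\int_{\R^2}\psi_a(x')\,\Delta'\tau(x',0)\dd x'=\frac83a^3 .
\end{align*}
This is \eqref{law}.

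It remains to identify $V$. The horizontal part of $V_*$ is solenoidal in $x'$, and $W_*$ and $\zeta_*$ are axisymmetric. Hence, by \eqref{norm},
\[
\int_{\R^3}\nabla'V:\nabla'V_*=\int_{\R^3}\big(\overline\zeta\,\zeta_*+\nabla'\overline W\cdot\nabla'W_*\big)=\frac83a^3 .
\]
By \eqref{scaled} and \eqref{law}, $\limsup_k\|\nabla'V_k\|_{L^2}^2\le\frac83a^3$. Expanding the square, we obtain
\[
\limsup_{k\to\infty}\|\nabla'V_k-\nabla'V_*\|_{L^2}^2\le\frac83a^3-\frac{16}3a^3+\frac83a^3=0 .
\]
In particular, $V-V_*$ depends only on $z$. The $\kappa_R$-averages of $V_*$ tend to zero as $R\to\infty$, and so do those of $V$ by \eqref{normal}. Therefore $V=V_*$. \qed

\end{document}
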